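\documentclass[a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IS}{\mathbb{S}}

\begin{document}

\title{Fundamental groups of manifolds\\ all of whose geodesics are closed}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
A closed Riemannian manifold all of whose geodesics are closed has finite fundamental group. We ask whether this group is always that of a spherical space form. Using Morse theory on path and loop spaces, we prove that every triangle in a Zoll sphere of period $2\pi$ has perimeter at most $2\pi$, with no assumption on the curvature, and we determine the case of equality. We deduce that every subgroup of order $3p$ of the fundamental group is cyclic, for every prime $p$. This answers the question affirmatively in all dimensions $2^a3^b-1$. The question remains open in the other odd dimensions.
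\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{Besse manifold} is a closed connected Riemannian manifold $M$ of dimension $n\geq2$ all of whose geodesics are closed. By the theorems of Wadsley and of Bott and Samelson, $\pi_1(M)$ is finite and the universal cover has the cohomology ring of a compact rank one symmetric space \cite{Be,Da}. If the universal cover is a sphere, then its prime geodesics all have the same length, as Berger had conjectured. This is due to Gromoll and Grove \cite{GG} for $n=2$, to Radeschi and Wilking \cite{RW} for $n\geq4$ and to Dittmer \cite{Di} for $n=3$.

Spherical space forms are Besse manifolds, and it is natural to ask whether they account for all the fundamental groups that occur. For groups of even order the answer is yes. Indeed, Besse metrics on homotopy real projective spaces have constant curvature by Pries \cite{Pr} for $n=2$ and by Lin and Schmidt \cite{LS} for $n\geq4$, and dimension three is covered by Perelman's work.

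A group of odd order is the group of a spherical space form if and only if all its subgroups of order $pq$ are cyclic, for all primes $p$ and $q$ \cite{Wo}. The topology of the sphere forces this condition for $q=p$ and, by Milnor's theorem \cite{Mi1}, for $q=2$. It forces none of the others \cite{Pe,MTW}. For instance, the non-abelian group of order $21$ acts freely and smoothly on $\IS^5$. Our first result shows that a Besse metric imposes the next condition in this list.

\begin{theoremx}\label{thmA}
Let $M$ be a Besse manifold and let $p$ be a prime. Then every subgroup of $\pi_1(M)$ of order $3p$ is cyclic.
\end{theoremx}

This determines the possible groups in infinitely many dimensions, among them $5$, $11$, $17$, $23$ and $35$.

\begin{theoremx}\label{thmB}
Let $n\geq2$ and suppose that $n+1$ has no prime factor greater than three. A group is the fundamental group of an $n$-dimensional Besse manifold if and only if it is the fundamental group of an $n$-dimensional spherical space form.
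\end{theoremx}

We do not settle the question in general. What remains is to exclude the non-abelian groups of order $pq$ with $5\leq q<p$, which can only occur if $2q$ divides $n+1$.

Both theorems come from a metric inequality. By a \emph{Zoll sphere} we mean a closed Riemannian manifold homotopy equivalent to $\IS^n$ on which every unit speed geodesic has least period $2\pi$. The geodesics need not be simple.

\begin{theoremx}\label{thmC}
Let $N$ be a Zoll sphere of dimension $n\geq3$, let $x_1,x_2,x_3\in N$ be distinct, and put $d_i=d(x_i,x_{i+1})$, with indices modulo three. Then
\[
d_1+d_2+d_3\leq2\pi .
\]
If equality holds, there is a unit speed geodesic $\gamma$ with $\gamma(0)=x_1$, $\gamma(d_1)=x_2$ and $\gamma(d_1+d_2)=x_3$.
\end{theoremx}

For manifolds of sectional curvature at least one, this inequality is a classical consequence of Toponogov's theorem. Here periodicity takes the place of the curvature bound.

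To prove Theorem \ref{thmC}, we first observe that the lengths of the geodesics from $x$ to $y$ avoid the open interval of radius $d(x,y)$ around $2\pi$. It follows that the generator $u$ of the $(n-1)$-dimensional homology of the path space is carried by paths of length at most $2\pi-d(x,y)$, up to an arbitrarily small error. Concatenating three such cycles represents $u^3$ by loops of length about $6\pi-d_1-d_2-d_3$ or less. On the other hand, Morse--Bott theory on the free loop space shows that $u^3$ cannot be represented below length $4\pi$. The use of products to estimate critical levels goes back to Gromov \cite{Gr}, and was developed by Goresky and Hingston \cite{GH}.

For Theorem \ref{thmA} we note that an isometry of order three without fixed points moves every point by at least $2\pi/3$. A non-abelian group of order $3p$ would therefore produce triangles of perimeter $2\pi$, and too many of them to be compatible with the equality case.

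\section{Preliminaries}

Homology is taken with coefficients in $\IZ/2\IZ$ unless stated otherwise.

\subsection{Besse manifolds and their covers}

We use the following known results. Let $M$ be a Besse manifold of dimension $n$, with Riemannian universal cover $N$.

\begin{enumerate}
\item[(B1)] The group $\pi_1(M)$ is finite, and $N$ is a Besse manifold with the integral cohomology ring of a compact rank one symmetric space \cite[Chapter 7]{Be}, \cite{Da}.
\item[(B2)] If $N$ is homeomorphic to $\IS^n$ and $n\geq4$, then all prime geodesics of $N$ have the same length \cite{RW}.
\item[(B3)] If $M$ is homotopy equivalent to $\IR P^n$ and $n\geq4$, then $M$ has constant curvature \cite{LS}.
\item[(B4)] A closed three-manifold with finite fundamental group is diffeomorphic to a spherical space form (Perelman, see \cite{MT}).
\end{enumerate}

\begin{lemma}\label{reduction}
Suppose that $\pi_1(M)$ is not the fundamental group of an $n$-dimensional spherical space form. Then $n$ is odd, $n\geq5$, the order of $\pi_1(M)$ is odd, and $N$ is a Zoll sphere after rescaling.
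\end{lemma}

\begin{proof}
Suppose that $n$ is even. By (B1), the ring $H^*(N;\IZ)$ is generated by one element of even degree. A deck transformation that fixes this generator has Lefschetz number $\chi(N)>0$, so it is the identity. Hence $\pi_1(M)$ has order at most two, contrary to the hypothesis.

Thus $n$ is odd, and $n\geq5$ by (B4). By (B1), $N$ is a homotopy sphere, hence homeomorphic to $\IS^n$, and (B2) applies. If $\pi_1(M)$ contained an involution, the quotient of $N$ by it would be a Besse manifold homotopy equivalent to $\IR P^n$. By (B3), $N$ would be round and $M$ would be a spherical space form.
\end{proof}

\subsection{Finite groups acting on spheres}

Let $G$ be a finite group that acts freely on a closed manifold homotopy equivalent to $\IS^n$, with $n$ odd.

\begin{enumerate}
\item[(G1)] The cohomology of $G$ is periodic, and its least period divides $n+1$. The Sylow subgroups of odd order are cyclic \cite[Chapter VI]{Br}.
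\item[(G2)] If all Sylow subgroups are cyclic, then
\[
G=\langle A,B\mid A^m=B^k=1,\ BAB^{-1}=A^r\rangle,\qquad \gcd((r-1)k,m)=1,\quad r^k\equiv1\bmod m
\]
\cite[Section 5.4]{Wo}. The least period is then $2e$, where $e$ is the order of $r$ modulo $m$ \cite{Sw}. In particular, a non-abelian group of order $pq$, with primes $q<p$, has period $2q$.
\item[(G3)] If, in the situation of (G2), every subgroup whose order is a product of two primes is cyclic, then $G$ acts freely and orthogonally on $\IS^{2e-1}$ \cite[Section 5.5]{Wo}.
\end{enumerate}

Conversely, in the group of any spherical space form, every subgroup whose order is a product of two primes is cyclic \cite[Section 5.3]{Wo}.

\subsection{Path spaces and the free loop space}

From now on $N$ is a Zoll sphere of dimension $n\geq3$. Let $P(x,y)$ be the Hilbert manifold of $H^1$-paths $[0,1]\to N$ from $x$ to $y$, and let $\Lambda=H^1(\IR/\IZ,N)$. On both spaces we consider
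\[
E(c)=\int_0^1|\dot c(t)|^2\,dt,\qquad F=\sqrt E .
\]
The critical points of $E$ are the geodesics and the closed geodesics, respectively, and on these $F$ is the length. Superscripts denote sublevel sets of $F$, as in $P(x,y)^{\leq a}$ and $\Lambda^{<a}$. The negative gradient flow of $E$ exists for all positive times. We refer to \cite{Kl,Mi2} for these facts.

Since $N$ is a homotopy sphere, the Pontryagin ring of its based loop space is $(\IZ/2\IZ)[u]$, with $u$ of degree $n-1$. Attaching a fixed path identifies $P(x,y)$ with the based loop space up to homotopy. We also write $u$ for the nonzero element of $H_{n-1}(P(x,y))$. These identifications are compatible with concatenation, because $N$ is simply connected.

The spectral sequence of the evaluation fibration $\Lambda\to N$ collapses modulo two (see \cite{Zi} and \cite{CJY} for the homology of the free loop space of a sphere). In particular,
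\begin{equation}\label{inject}
\text{the image of }u^3\text{ in }H_{3n-3}(\Lambda)\text{ is nonzero},
\end{equation}
and the lowest nonzero homology group of the pair $(\Lambda,N)$ lies in degree $n-1$. Here $N\subset\Lambda$ is the set of constant loops.

\subsection{Critical manifolds and their indices}

The positive critical values of $F$ on $\Lambda$ are the numbers $2\pi m$ with $m\geq1$. The critical set $K_m$ at level $2\pi m$ is diffeomorphic to the unit tangent bundle $T^1N$. The time $2\pi$ map of the geodesic flow is the identity, so all normal Jacobi fields are $2\pi$-periodic. The nullity along $K_m$ is therefore $2n-1=\dim K_m$, and $K_m$ is a connected nondegenerate critical manifold. The following computation is classical \cite[Chapter 7]{Be}, \cite{GH}, and we include it for completeness.

\begin{lemma}\label{index}
The index of $K_1$ is $n-1$. Along every unit speed geodesic there are exactly $2n-2$ conjugate times in $(0,2\pi]$, counted with multiplicity.
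\end{lemma}

\begin{proof}
Let $c\in K_m$. Every vector in $T_{c(0)}N$ is the initial value of a periodic Jacobi field. Thus every periodic vector field along $c$ is the sum of a field vanishing at $0$ and a field in the kernel of the index form. The index of $c$ in $\Lambda$ is therefore its index with fixed endpoints, which is its number of interior conjugate points.

Let $k$ be the index of $K_1$. The time $2\pi$ is conjugate with multiplicity $n-1$, so by periodicity $K_m$ has index $mk+(m-1)(n-1)$. For $m\geq2$ this is at least $k+2$. By Morse--Bott theory, the lowest nonzero homology group of $(\Lambda,N)$ lies in degree $k$. Hence $k=n-1$, and both claims follow.
\end{proof}

\section{The perimeter of triangles}

We first bound the level of $u^3$ from below and the level of $u$ from above. Theorem \ref{thmC} follows by comparing the two bounds.

\begin{lemma}\label{lower}
We have $H_{3n-3}(\Lambda^{<4\pi})=0$.
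\end{lemma}

\begin{proof}
The only critical manifolds in $\Lambda^{<4\pi}$ are $N$ and $K_1$. Morse--Bott theory, Lemma \ref{index} and the Thom isomorphism give
\[
H_j(\Lambda^{<4\pi},N)\cong H_{j-(n-1)}(T^1N).
\]
By the Gysin sequence, the homology of $T^1N$ is concentrated in the degrees $0$, $n-1$, $n$ and $2n-1$. Consequently $H_j(\Lambda^{<4\pi})$ vanishes unless
\[
j\in\{0,\ n-1,\ n,\ 2n-2,\ 2n-1,\ 3n-2\}.
\]
For $n\geq3$ we have $2n-1<3n-3<3n-2$.
\end{proof}

\begin{lemma}\label{upper}
Let $x\neq y$ and $\varepsilon>0$. The class $u\in H_{n-1}(P(x,y))$ is represented by a cycle in
\[
P(x,y)^{\leq2\pi-d(x,y)+\varepsilon}.
\]
\end{lemma}

\begin{proof}
Put $d=d(x,y)$ and $a=2\pi-d+\varepsilon$. We may assume that $\varepsilon<d$. Let $\gamma$ be a unit speed geodesic with $\gamma(0)=x$ and $\gamma(\ell)=y$. Since $\gamma(2\pi)=x$, we have
\[
|\ell-2\pi|\geq d .
\]
Thus $a$ is a regular value of $F$, and every geodesic from $x$ to $y$ of length greater than $a$ has length greater than $2\pi$. By Lemma \ref{index}, its index is at least $2n-2$.

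These geodesics may be degenerate. However, on a finite-dimensional approximation by broken geodesics we can perturb $E$ above the level $a^2$ to a Morse function, and a sufficiently $C^2$-small perturbation preserves the lower bound on the indices \cite[Lemmas 22.4 and 22.5]{Mi2}. Hence
\[
H_j\bigl(P(x,y),P(x,y)^{\leq a}\bigr)=0\qquad\text{for }j<2n-2 .
\]
The case $j=n-1$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Suppose that $d_1+d_2+d_3\geq2\pi$. We show that equality holds and that the required geodesic exists. A minimizing geodesic has length at most $\pi$, so the numbers $\ell_i=2\pi-d_i$ are positive. Put
\[
L=\ell_1+\ell_2+\ell_3\leq4\pi,\qquad P_i=P(x_i,x_{i+1}).
\]
Let $\mu:P_1\times P_2\times P_3\to\Lambda$ be the concatenation in which the $i$-th path is run through in time $\ell_i/L$. This map is continuous, and
\begin{equation}\label{energy}
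E(\mu(c_1,c_2,c_3))=L\sum_{i=1}^3\frac{E(c_i)}{\ell_i}.
\end{equation}

There is a deformation retraction of $P_i^{\leq2\pi}$ onto a compact set $B_i$ of broken geodesics which does not increase the energy \cite[\S16]{Mi2}. For $0\leq\varepsilon<\min_i d_i$ consider the compact set
\[
Z_\varepsilon=\mu\bigl(B_1^{\leq\ell_1+\varepsilon}\times B_2^{\leq\ell_2+\varepsilon}\times B_3^{\leq\ell_3+\varepsilon}\bigr)\subset\Lambda .
\]
By \eqref{energy}, $F\leq L\leq4\pi$ on $Z_0$. By Lemma \ref{upper}, for every $\varepsilon>0$ the set $Z_\varepsilon$ carries a cycle representing the image of $u^3$ in $H_{3n-3}(\Lambda)$.

We claim that $Z_0$ contains a closed geodesic of length $4\pi$. Let $\Psi:\Lambda\to\Lambda$ be the time one map of the negative gradient flow, and put
\[
O=\Psi^{-1}(\Lambda^{<4\pi}).
\]
This open set contains every loop in $\Lambda^{\leq4\pi}$ that is not a closed geodesic of length $4\pi$. If the claim is false, then $Z_0\subset O$. Since the $B_i$ are compact, it follows that $Z_\varepsilon\subset O$ for some $\varepsilon>0$. As $\Psi$ is homotopic to the identity, the image of $u^3$ is then represented by a cycle in $\Psi(Z_\varepsilon)\subset\Lambda^{<4\pi}$. This contradicts \eqref{inject} and Lemma \ref{lower}, and the claim follows.

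In particular $L=4\pi$, that is, $d_1+d_2+d_3=2\pi$. Parametrizing the closed geodesic in $Z_0$ by arc length gives a geodesic $\beta$ with
\[
\beta(0)=x_1,\qquad \beta(2\pi-d_1)=x_2,\qquad \beta(4\pi-d_1-d_2)=x_3 .
\]
Since $\beta$ is $2\pi$-periodic, $\gamma(t)=\beta(-t)$ has the required properties.
\end{proof}

\section{Isometries of order three}

We begin with the standard fact that an isometry translates every segment along which its displacement is minimal.

\begin{lemma}\label{displacement}
Let $h$ be an isometry of $N$ of finite order $q$ without fixed points, and let $\delta=\min_x d(x,hx)$. If $\gamma$ is a unit speed geodesic with $\gamma(\delta)=h\gamma(0)$, then
\[
\gamma(t+\delta)=h\gamma(t)\qquad\text{for all }t\in\IR .
\]
Moreover, $\delta\geq2\pi/q$.
\end{lemma}

\begin{proof}
The path consisting of $\gamma|_{[\delta/2,\delta]}$ followed by $h\gamma|_{[0,\delta/2]}$ joins $\gamma(\delta/2)$ to its image under $h$ and has length $\delta$. By the definition of $\delta$ it is minimizing, so it has no corner. Hence $\dot\gamma(\delta)=dh(\dot\gamma(0))$, which proves the first claim.

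Such a geodesic exists because $N$ is compact. It satisfies $\gamma(t+q\delta)=h^q\gamma(t)=\gamma(t)$. Since $\delta>0$ and the least period of $\gamma$ is $2\pi$, we obtain $q\delta\geq2\pi$.
\end{proof}

\begin{prop}\label{three}
Let $G$ be a group that acts freely and isometrically on a Zoll sphere $N$ of dimension at least three.
\begin{enumerate}
\item[(i)] Every element of $G$ of order three moves every point by exactly $2\pi/3$.
\item[(ii)] If $a$, $b$ and $ab$ all have order three, then $a=b$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $a$ have order three and let $x\in N$. The three sides of the triangle $x,ax,a^2x$ have length $d(x,ax)$. This number is at least $2\pi/3$ by Lemma \ref{displacement} and at most $2\pi/3$ by Theorem \ref{thmC}. This proves (i).

For (ii) consider the triangle $x,ax,abx$. By (i), its sides have lengths
\[
d(x,ax)=\tfrac{2\pi}{3},\qquad d(ax,abx)=d(x,bx)=\tfrac{2\pi}{3},\qquad d(abx,x)=\tfrac{2\pi}{3}.
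\]
The equality case of Theorem \ref{thmC} gives a unit speed geodesic $\gamma$ with
\[
\gamma(0)=x,\qquad\gamma(2\pi/3)=ax,\qquad\gamma(4\pi/3)=abx .
\]
Lemma \ref{displacement}, applied to $a$ and this geodesic, gives $\gamma(4\pi/3)=a^2x$. Thus $abx=a^2x$. The action is free, so $b=a$.
\end{proof}

\section{The fundamental group}

\begin{proof}[Proof of Theorem \ref{thmA}]
The statement holds for the groups of spherical space forms. By Lemma \ref{reduction}, we may therefore assume that $\pi_1(M)$ has odd order and acts freely and isometrically on a Zoll sphere of dimension at least five. In particular $p\neq2$, and the case $p=3$ follows from (G1).

Let $p\geq5$ and suppose that $H\subset\pi_1(M)$ is a non-cyclic subgroup of order $3p$. Then $H$ has a normal subgroup $P$ of order $p$ with $H/P\cong\IZ/3\IZ$. Every element of $H\setminus P$ has order divisible by three and different from $3p$, hence equal to three. Choose $a\in H\setminus P$ and $1\neq g\in P$, and put $b=ga$. The elements $a$, $b$ and $ab$ all lie outside $P$, so they have order three. Proposition \ref{three} gives $a=b$, contradicting $g\neq1$.
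\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Spherical space forms are Besse manifolds, which proves one implication. For the other, let $M$ be an $n$-dimensional Besse manifold and suppose that $G=\pi_1(M)$ is not the group of an $n$-dimensional spherical space form. By Lemma \ref{reduction}, $n$ is odd and $G$ is a group of odd order acting freely on a homotopy $n$-sphere. By (G1) all its Sylow subgroups are cyclic, so (G2) applies and $2e$ divides $n+1$.

Let $H\subset G$ have order $pq$, with primes $q\leq p$, and suppose that $H$ is not cyclic. Since the Sylow subgroups are cyclic, $q<p$ and $H$ is non-abelian. By (G1) and (G2), applied to $H$, the number $2q$ divides $n+1$. As $q$ is odd, the hypothesis on $n$ gives $q=3$, which contradicts Theorem \ref{thmA}.

Thus (G3) applies, and $G$ has an orthogonal representation of dimension $2e$ which is free on the unit sphere. The sum of $(n+1)/(2e)$ copies of this representation gives a free orthogonal action of $G$ on $\IS^n$. This contradicts our assumption on $G$ and completes the proof.
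\end{proof}

\end{document}
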